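\documentclass[11pt,reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{esint}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thmM}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bm}{\mathbf{m}}

\numberwithin{equation}{section}

\begin{document}

\title{Averages of simplex Hilbert transforms in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass[2020]{Primary 42B20; Secondary 42B15, 60G42}
\keywords{multilinear singular integrals, simplex Hilbert transform, twisted paraproduct}

\begin{abstract}
We prove that the averaged simplex Hilbert transform of Durcik and Roos, and also its maximal truncation, is bounded in every dimension and for all H\"older exponents with $1<p_1,\dots,p_n<\infty$. The same range is obtained for the $n$-linear twisted paraproduct. These are the first bounds in dimensions four and higher, and in dimension two they remove the restriction $r<2$ on the target space $L^r$.
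\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge 2$ and let $e_1,\dots,e_n$ be the standard basis of $\R^n$. This paper is about the truncated $n$-linear singular integrals
\begin{equation}\label{eqn:mainop}
T^{(n)}_{\varepsilon,R}(F_1,\dots,F_n)(x)=\int_{\varepsilon<|t|<R}\int_{[0,1]^{n-1}}\Big(\prod_{j=1}^{n-1}F_j(x+t\alpha_je_j)\Big)F_n(x+te_n)\,d\alpha\,\frac{dt}{t}.
\end{equation}
We write $T^{(n)}$ for their limit as $\varepsilon\to0$ and $R\to\infty$, and $T^{(n)}_*=\sup_{0<\varepsilon<R}|T^{(n)}_{\varepsilon,R}|$. Pairing $T^{(n)}$ with a function $F_0$ gives the form $\Lambda^{(n)}(F_0,\dots,F_n)$ of Durcik and Roos \cite{DR21}. Our main result is as follows.

\begin{thmM}\label{thm:main}
Let $n\ge2$ and
\begin{equation}\label{eqn:exponents}
p_1,\dots,p_n\in(1,\infty),\qquad \frac1r=\frac1{p_1}+\dots+\frac1{p_n}.
\end{equation}
There is a constant $c$, depending only on $p_1,\dots,p_n$, such that for all $F_j\in L^{p_j}(\R^n)$,
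\begin{equation}\label{eqn:maxbound}
\|T^{(n)}_*(F_1,\dots,F_n)\|_r\le c\prod_{j=1}^n\|F_j\|_{p_j},
\end{equation}
and the limit defining $T^{(n)}$ exists almost everywhere and in $L^r$. For $p_0,\dots,p_n\in[1,\infty]$ with $\sum_{j=0}^np_j^{-1}=1$, an estimate
\begin{equation}\label{eqn:formbound}
|\Lambda^{(n)}(F_0,\dots,F_n)|\le c\prod_{j=0}^n\|F_j\|_{p_j}
\end{equation}
holds if and only if $p_1,\dots,p_n$ are all finite.
\end{thmM}

In \cite{DR21} the estimate \eqref{eqn:formbound} was proved for $n=2$ when $2<p_0<\infty$ and $p_1,p_2<\infty$, and for $n=3$ when $4<p_0<\infty$ and $p_1,p_2,p_3<4$. The ``only if'' part of Theorem \ref{thm:main} is also from \cite{DR21}. For $n=2$, a recent theorem of Lin and Slav\'ikov\'a \cite{LS26} on rough kernels bounds $T^{(2)}$ whenever $r<2$.

Without the average in $\alpha$, the integral \eqref{eqn:mainop} is the \emph{simplex Hilbert transform}. For general $n$, the best available bounds for it grow with the length of the truncation \cite{DKT19}. For $n=2$, a preprint of OpenAI \cite{OAI26} gives an $L^3\times L^3\to L^{3/2}$ bound for its maximal truncation, and averaging that bound yields \eqref{eqn:maxbound} for $n=2$, $p_1=p_2=3$. We do not use \cite{OAI26}, and we prove nothing about the operator without the average. For the relation between $\Lambda^{(n)}$ and the Calder\'on commutators see \cite{DR21}.

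The restrictions in \cite{DR21,LS26} come from the \emph{twisted paraproduct}
\begin{equation}\label{eqn:twisted}
T_m(F_1,\dots,F_n)(x)=\int_{(\R^n)^n}m(\tau_{11},\dots,\tau_{nn})\prod_{j=1}^n\widehat{F_j}(\tau_j)e^{2\pi ix\cdot\tau_j}\,d\tau,
\end{equation}
where $\tau_j=(\tau_{j1},\dots,\tau_{jn})$. Given $\theta\in(0,\infty)^n$, we consider symbols $m\in C^\infty(\R^n\setminus\{0\})$ such that for all multi-indices $\beta$,
\begin{equation}\label{eqn:symbol}
|\partial^\beta m(\xi)|\le c_\beta\Big(\sum_{j=1}^n|\xi_j|^{1/\theta_j}\Big)^{-\theta\cdot\beta}.
\end{equation}
The isotropic case is $\theta=(1,\dots,1)$. For $n=2$ this operator goes back to Demeter and Thiele \cite{DT10}. It was bounded for $r<2$ by Kova\v{c} \cite{Kov12}, with part of the range due to Bernicot \cite{Ber12}; see \cite{CDR21} for anisotropic symbols. Whether it is bounded for any $r\ge2$ is listed as open in \cite{LS26}. For $n=3$, bounds for $1<r<\frac43$ and $p_1,p_2,p_3<4$ are in \cite{DR21} and, for anisotropic symbols, in the work of Durcik, Fraccaroli and Roos \cite{DFR26}. The latter paper records that no bound is known for any $n\ge4$. We obtain the full open range in all of these cases.

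\begin{thmM}\label{thm:smooth}
Let $n\ge2$ and assume \eqref{eqn:exponents} and \eqref{eqn:symbol}. Then for all Schwartz functions $F_1,\dots,F_n$,
\[ \|T_m(F_1,\dots,F_n)\|_r\le c\prod_{j=1}^n\|F_j\|_{p_j}, \]
where $c$ depends only on $\theta$, the exponents, and finitely many of the $c_\beta$.
\end{thmM}

By \cite[Theorem 2]{DR21}, Theorem \ref{thm:smooth} already implies \eqref{eqn:formbound} for $p_0,\dots,p_n\in(1,\infty)$. To reach maximal truncations and $r\le1$ we instead derive both theorems from a dyadic estimate. Let $\kappa_1,\dots,\kappa_n:\Z\to\Z$ be non-decreasing and surjective. Let $\E^j_k$ be the operator that averages in the $j$th variable over dyadic intervals of length $2^{-\kappa_j(k)}$, and let $\Delta^j_k=\E^j_{k+1}-\E^j_k$. Define
\[ \Pi_*(F_1,\dots,F_n)=\sup_{a<b}\Big|\sum_{a\le k<b}\Big(\prod_{j=1}^{n-1}\E^j_kF_j\Big)\Delta^n_kF_n\Big|. \]

\begin{thmM}\label{thm:dyadic}
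Let $n\ge2$ and assume \eqref{eqn:exponents}. Then
\[ \|\Pi_*(F_1,\dots,F_n)\|_r\le c\prod_{j=1}^n\|F_j\|_{p_j}, \]
where $c$ depends only on $p_1,\dots,p_n$.
\end{thmM}

The proof has two steps. The first is a bilinear estimate in $L^s$ for arbitrarily large $s$. We place the dualizing function, multiplied by a small real parameter $t$, in the off-diagonal part of a positive quadratic form, and minimize over an increasing sequence of subspaces. Comparing consecutive minima controls a power series in $t$ whose linear coefficient is the quantity we want. The higher coefficients obey a much weaker bound, which comes from Kova\v{c}'s telescoping argument for box norms \cite{Kov12}. Bernstein's inequality for polynomials then extracts the linear coefficient, and only the logarithm of the weaker bound enters. Projections adapted to a perturbed inner product are familiar from Coifman, Jones and Semmes \cite{CJS89}. Extracting Taylor coefficients by polynomial inequalities is also a known device; see for instance \cite{CGH24}.

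In the second step we regard the bilinear paraproduct as the L\'evy area of two martingales with different filtrations. The sewing argument of Young \cite{You36}, Lyons \cite{Lyo98} and Gubinelli \cite{Gub04} then bounds the $n$-linear sum pointwise in terms of these areas. For martingales with a common filtration, the link between paraproducts and rough paths is developed in \cite{KZK19,FZK23}.

\smallskip
{\noindent\em Organization of the paper.} Theorems \ref{thm:main} and \ref{thm:smooth} are deduced from Theorem \ref{thm:dyadic} in \S\ref{sec:main}. The bilinear estimate is in \S\ref{sec:plane}, and the proof of Theorem \ref{thm:dyadic} is completed in \S\ref{sec:space}. In \S\ref{sec:comments} we discuss the range of exponents, including the last assertion of Theorem \ref{thm:main}.

\section{Main argument}\label{sec:main}

Throughout this section we assume Theorem \ref{thm:dyadic} and fix exponents as in \eqref{eqn:exponents}. Condition \eqref{eqn:symbol} is unchanged, up to constants, when $\theta$ is multiplied by a positive number. We may therefore take $\theta\in(0,1]^n$, and we set $\kappa_j(k)=\lfloor\theta_jk\rfloor$. For Theorem \ref{thm:main} we take all $\theta_j=1$.

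We write $\cM^j$ for the Hardy--Littlewood maximal operator in the $j$th variable, and
\[ M^jF=\sup_k|\E^j_kF|,\qquad S^jF=\Big(\sum_k|\Delta^j_kF|^2\Big)^{1/2}. \]
The inequalities of Doob and Burkholder \cite{Bur66}, applied on each fiber, give
\begin{equation}\label{eqn:burkholder}
\|M^jF\|_p\approx_p\|F\|_p\approx_p\|S^jF\|_p\qquad(F\in L^p,\ 1<p<\infty).
\end{equation}

\subsection{Approximate martingales}

For a function $\sigma$ on $\R$, let $\|\sigma\|_*$ be the sum of $\sup_t(1+|t|)^3|\sigma(t)|$ and the total variation of $\sigma$. Let $F*_{j,k}\sigma$ denote the convolution of $F$, in the $j$th variable, with $2^{\theta_jk}\sigma(2^{\theta_jk}\,\cdot)$. The next lemma combines two known estimates.

\begin{lemma}\label{lem:square}
Let $1<p<\infty$ and let $(\sigma_k)_{k\in\Z}$ be functions on $\R$ which all have the same integral $c$. Then
\[ \|(F*_{j,k}\sigma_k-c\,\E^j_kF)_k\|_{L^p(\ell^2)}\lesssim\sup_k\|\sigma_k\|_*\,\|F\|_p. \]
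\end{lemma}

\begin{proof}
By Fubini's theorem this is a one-dimensional statement. Assume $\|\sigma_k\|_*\le1$. If $c=0$, then $|\widehat{\sigma_k}(\xi)|\lesssim\min(|\xi|,|\xi|^{-1})$. Also, the maximal operator formed with the absolute values of the dilated kernels is bounded on every $L^q$, $q>1$. Under these two hypotheses the square function is bounded on every $L^p$, $1<p<\infty$, by \cite[Theorem B]{DRdF86}.

For general $c$, fix a Schwartz function $\phi$ with integral one. Jones, Seeger and Wright \cite{JSW08} (see also \cite[\S6]{Kov12}) proved that
\[ \|(f*2^l\phi(2^l\cdot)-\E_lf)_l\|_{L^p(\ell^2)}\lesssim\|f\|_p, \]
where $\E_l$ averages over dyadic intervals of length $2^{-l}$. We use this with $l=\kappa_j(k)$; each $l$ occurs boundedly often. Since $2^{\kappa_j(k)}\approx2^{\theta_jk}$, the difference between the $k$th kernel and $c\,2^l\phi(2^l\cdot)$ is covered by the case $c=0$.
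\end{proof}

For a sequence $U=(U_k)_{k\in\Z}$ of functions on $\R^n$ define
\[ \|U\|_{j,p}=\inf_{G\in L^p}\Big(\|G\|_p+\|(U_k-\E^j_kG)_k\|_{L^p(\ell^2)}\Big). \]
Theorem \ref{thm:dyadic} extends to such sequences by summation by parts, much as in \cite[\S6]{Kov12}.

\begin{lemma}\label{lem:approx}
For sequences $U^1,\dots,U^n$ and every $j\in\{1,\dots,n\}$,
\[ \Big\|\sup_{a<b}\Big|\sum_{a\le k<b}(U^j_{k+1}-U^j_k)\prod_{i\ne j}U^i_k\Big|\Big\|_r\lesssim\prod_{i=1}^n\|U^i\|_{i,p_i}. \]
\end{lemma}

\begin{proof}
After permuting coordinates, $j=n$. Write $U^i_k=\E^i_kG_i+R^i_k$ and set
\[ B_i=M^iG_i+S^iG_i+\Big(\sum_k|R^i_k|^2\Big)^{1/2},\qquad Z_k=\prod_{i<n}\E^i_kG_i. \]
At each point, the sequences $\prod_{i<n}U^i_k-Z_k$ and $Z_{k+1}-Z_k$ have $\ell^2$ norm $\lesssim\prod_{i<n}B_i$, and $U^n_{k+1}-U^n_k$ has $\ell^2$ norm $\lesssim B_n$. We may thus replace $\prod_{i<n}U^i_k$ by $Z_k$ at the cost of an error $O(B_1\cdots B_n)$. The sum
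\[ \sum_{a\le k<b}Z_k(R^n_{k+1}-R^n_k)=Z_bR^n_b-Z_aR^n_a-\sum_{a\le k<b}(Z_{k+1}-Z_k)R^n_{k+1} \]
is $O(B_1\cdots B_n)$ as well. What is left is at most $\Pi_*(G_1,\dots,G_n)$. Now use Theorem \ref{thm:dyadic}, H\"older's inequality and \eqref{eqn:burkholder}.
\end{proof}

\subsection{The smooth case}

We prove Theorem \ref{thm:smooth} by the usual cone decomposition. Let $\varphi$ be smooth with $\one_{[-1,1]}\le\varphi\le\one_{[-2,2]}$. Put $\delta_k\xi=(2^{-\theta_1k}\xi_1,\dots,2^{-\theta_nk}\xi_n)$ and
\[ \chi_j(\xi)=\big(\varphi(2^{-\theta_j}\xi_j)-\varphi(\xi_j)\big)\prod_{i<j}\varphi(2^{-\theta_i}\xi_i)\prod_{i>j}\varphi(\xi_i). \]
By telescoping, $\sum_{j,k}\chi_j(\delta_k\xi)=1$ for $\xi\ne0$. The functions $m(\delta_{-k}\xi)\chi_j(\xi)$ are supported in $[-4,4]^n\cap\{|\xi_j|\ge1\}$, and by \eqref{eqn:symbol} their derivatives are bounded uniformly in $k$. Expanding them in Fourier series on $[-8,8]^n$, we obtain
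\begin{equation}\label{eqn:cone}
m(\xi)=\sum_{j=1}^n\sum_{\nu\in\Z^n}\sum_{k\in\Z}c_{j,k,\nu}\,\psi^{\nu_j}(2^{-\theta_jk}\xi_j)\prod_{i\ne j}\varphi^{\nu_i}(2^{-\theta_ik}\xi_i),
\end{equation}
with $|c_{j,k,\nu}|\lesssim_L(1+|\nu|)^{-L}$ for every $L$. Here $\varphi^l(\eta)$ is $e^{2\pi il\eta/16}$ times a fixed smooth function supported in $[-8,8]$ and equal to one on $[-4,4]$. Likewise $\psi^l(\eta)$ is $e^{2\pi il\eta/16}$ times a fixed smooth function supported in $\{\frac12\le|\eta|\le8\}$ and equal to one on $\{1\le|\eta|\le4\}$.

Fix $j$ and $\nu$. For $i\ne j$, let $U^i_k$ be the result of applying the multiplier $\varphi^{\nu_i}(2^{-\theta_ik}\xi_i)$ to $F_i$. Lemma \ref{lem:square} gives $\|U^i\|_{i,p_i}\lesssim(1+|\nu|)^C\|F_i\|_{p_i}$ with an absolute constant $C$. Let $U^j_k$ and $G$ be the results of applying to $F_j$ the multipliers
\[ \sum_{l<k}c_{j,l,\nu}\psi^{\nu_j}(2^{-\theta_jl}\xi_j)\qquad\text{and}\qquad\sum_{l\in\Z}c_{j,l,\nu}\psi^{\nu_j}(2^{-\theta_jl}\xi_j), \]
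respectively. By Mikhlin's theorem, $\|G\|_{p_j}\lesssim_L(1+|\nu|)^{C-L}\|F_j\|_{p_j}$. The function $U^j_k-G*_{j,k}\check\varphi$ is obtained from $F_j$ by the multiplier
\[ \sum_{l\in\Z}c_{j,l,\nu}\psi^{\nu_j}(2^{-\theta_jl}\xi_j)\big(\one_{l<k}-\varphi(2^{-\theta_jk}\xi_j)\big), \]
in which only terms with $|l-k|\le3/\theta_j$ survive. Hence it equals $F_j*_{j,k}\sigma_k$, where $\sigma_k$ has integral zero and $\|\sigma_k\|_*\lesssim_L(1+|\nu|)^{C-L}$. Applying Lemma \ref{lem:square} to $F_j$ and to $G$, we get
\[ \|U^j\|_{j,p_j}\lesssim_L(1+|\nu|)^{C-L}\|F_j\|_{p_j}. \]
The operator belonging to the term $(j,\nu)$ of \eqref{eqn:cone} is the pointwise convergent series
\[ \sum_k(U^j_{k+1}-U^j_k)\prod_{i\ne j}U^i_k. \]
By Lemma \ref{lem:approx} its norm is $\lesssim_L(1+|\nu|)^{nC-L}$. Since $\|\cdot\|_r^{\min(r,1)}$ is subadditive, we can sum in $\nu$ once $L$ is large enough. This proves Theorem \ref{thm:smooth}.

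\subsection{The rough case}

We turn to \eqref{eqn:maxbound}. Now all $\theta_j=1$, and to begin with the $F_j$ are Schwartz functions. Put
\[ A^j_tF(x)=\int_0^1F(x+t\alpha e_j)\,d\alpha,\qquad I_k=[2^{-k-1},2^{-k}],\qquad J_k=I_k\cup(-I_k). \]
Let $V(u;I)$ be the supremum of $(\sum_l|u(t_{l+1})-u(t_l)|^{3/2})^{2/3}$ over finite increasing sequences in $I$. We will use Young's inequality \cite{You36}: for $C^1$ functions $u,v$ on a compact interval $I$,
\begin{equation}\label{eqn:young}
\Big|\int_Iuv'\,dt\Big|\lesssim\Big(\sup_I|u|+V(u;I)\Big)V(v;I).
\end{equation}
Suppressing the point $x$, write $a_j(t)=A^j_tF_j(x)$, $X^j_k=\E^j_kF_j(x)$ and
\[ \rho^j_k=\sup_{t\in J_k}|a_j(t)-X^j_k|+V(a_j;I_k)+V(a_j;-I_k). \]

\begin{lemma}\label{lem:short}
For $1<p<\infty$ we have $\|(\rho^j_k)_k\|_{L^p(\ell^2)}\lesssim\|F_j\|_p$.
\end{lemma}

We postpone the proof to the end of this section. Let $B_j=\cM^jF_j+(\sum_k(\rho^j_k)^2)^{1/2}$, so that $\|B_j\|_{p_j}\lesssim\|F_j\|_{p_j}$ and $|a_j(t)|+|X^j_k|\lesssim B_j$. Set
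\[ Z(t)=\prod_{j<n}a_j(t),\qquad Z_k=\prod_{j<n}X^j_k,\qquad T_k=\int_{J_k}Z(t)F_n(x+te_n)\frac{dt}t. \]
The absolute value of the integrand of $T_k$ has integral $O(B_1\cdots B_n)$ over $J_k$. Therefore
\begin{equation}\label{eqn:blocks}
T^{(n)}_*(F_1,\dots,F_n)\le\sup_{a<b}\Big|\sum_{a\le k<b}T_k\Big|+O(B_1\cdots B_n).
\end{equation}
Define
\[ D^j_k=\int_{J_k}a_j(t)\frac{dt}t\quad(j<n),\qquad D^n_k=\int_{J_k}F_n(x+te_n)\frac{dt}t, \]
\[ \mathrm{Err}_k=\sum_{i\ne j}\rho^i_k\rho^j_k\prod_{l\ne i,j}B_l. \]
By the Cauchy--Schwarz inequality, $\sum_k\mathrm{Err}_k\lesssim B_1\cdots B_n$. From $F_n(x+te_n)=a_n(t)+ta_n'(t)$ we get
\[ T_k=Z_kD^n_k+\int_{J_k}(Z(t)-Z_k)a_n'(t)\,dt+\int_{J_k}(Z(t)-Z_k)a_n(t)\frac{dt}t. \]
On each of $\pm I_k$, the supremum and the variation $V$ of $Z-Z_k$ are $\lesssim\sum_{j<n}\rho^j_k\prod_{l\ne j,n}B_l$. So the second term is $O(\mathrm{Err}_k)$ by \eqref{eqn:young}. In the third term we expand
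\[ (Z(t)-Z_k)a_n(t)=\sum_{j<n}(a_j(t)-X^j_k)\prod_{i\ne j}X^i_k+O(\mathrm{Err}_k), \]
where the product includes $i=n$. Since $\int_{J_k}dt/t=0$, we arrive at
\begin{equation}\label{eqn:linearized}
T_k=\sum_{j=1}^nD^j_k\prod_{i\ne j}X^i_k+O(\mathrm{Err}_k).
\end{equation}

Let $\omega_j(t)=\min(1,|t|)$ for $j<n$ and $\omega_n(t)=\one_{|t|>1}$. By Fubini's theorem, $D^j_k=U^j_{k+1}-U^j_k$ with
\[ U^j_k=\int_\R F_j(x+te_j)\,\omega_j(2^kt)\frac{dt}t. \]
Let $G_j=p.v.\int F_j(x+te_j)\,dt/t$, so that $\|G_j\|_{p_j}\lesssim\|F_j\|_{p_j}$. Let $\phi$ be smooth, even and compactly supported, with integral one. The function $\phi*p.v.\frac1t$ is smooth and odd. At infinity it equals $t^{-1}+O(|t|^{-3})$ and its derivative is $O(t^{-2})$. It follows that
\[ U^j_k-G_j*_{j,k}\phi=F_j*_{j,k}\sigma,\qquad \sigma(t)=(\phi*p.v.\tfrac1t)(t)-\frac{\omega_j(t)}t, \]
where $\sigma$ is odd and $\|\sigma\|_*<\infty$. Lemma \ref{lem:square} gives $\|U^j\|_{j,p_j}\lesssim\|F_j\|_{p_j}$. Trivially $\|X^i\|_{i,p_i}\le\|F_i\|_{p_i}$. Now \eqref{eqn:blocks}, \eqref{eqn:linearized} and Lemma \ref{lem:approx} yield \eqref{eqn:maxbound} for Schwartz functions.

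The supremum restricted to $2^{-K}\le\varepsilon<R\le2^K$ is $O(K\prod_j\cM^jF_j)$ and is sublinear in each argument. So \eqref{eqn:maxbound} extends to all $F_j\in L^{p_j}$ by density and monotone convergence. For Schwartz functions the limit $T^{(n)}$ exists everywhere, because $Z(t)F_n(x+te_n)$ is smooth and rapidly decreasing in $t$. Together with \eqref{eqn:maxbound}, this gives convergence almost everywhere and in $L^r$ for all $F_j\in L^{p_j}$.

\begin{proof}[Proof of Lemma \ref{lem:short}]
We may work with a Schwartz function $f$ of one variable. The differences $A_{\pm2^{-k}}f-\E_kf$ are handled by Lemma \ref{lem:square}. It therefore suffices to bound the variation terms, and by reflection only those over $I_k$.

Let $f=\sum_lf_l$ be a smooth Littlewood--Paley decomposition, with $\widehat{f_l}$ supported where $|\xi|\approx2^l$. Let $g_l$ be the Schwartz function with $g_l'=2^lf_l$, and let $h_l=2^{-l}f_l'$. Fix $1<q<\min(p,2)$ and put
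\[ W_l=\cM\big((|f_l|+|g_l|+|h_l|)^q\big)^{1/q}. \]
By Lemma \ref{lem:square} and the Fefferman--Stein inequality on $L^{p/q}(\ell^{2/q})$ \cite{FS71}, we have $\|(W_l)_l\|_{L^p(\ell^2)}\lesssim\|f\|_p$. It is thus enough to show that $u(t)=A_tf_l(x)$ satisfies
\begin{equation}\label{eqn:shortdecay}
V(u;I_k)\lesssim2^{-|l-k|/(3q')}W_l(x).
\end{equation}
If $l\le k$, we use $u'(t)=2^l\int_0^1\alpha h_l(x+\alpha t)\,d\alpha$ to get $\int_{I_k}|u'|\lesssim2^{l-k}W_l(x)$. If $l>k$, the identity $tu'(t)=f_l(x+t)-u(t)$ gives $\int_{I_k}|u'|\lesssim W_l(x)$. Moreover $u(t)=(g_l(x+t)-g_l(x))/(2^lt)$, and for $|y-x|\le2^{-k}$,
\[ |g_l(y)|\le2^l\int_y^{y+2^{-l}}(|g_l|+|f_l|)\lesssim2^{(l-k)/q}W_l(x). \]
Hence $\sup_{I_k}|u|\lesssim2^{-(l-k)/q'}W_l(x)$. Now \eqref{eqn:shortdecay} follows from
\[ V(u;I_k)\le\Big(\int_{I_k}|u'|\Big)^{2/3}\Big(2\sup_{I_k}|u|\Big)^{1/3}.\qedhere \]
\end{proof}

\section{\texorpdfstring{An estimate in $\R^2$}{An estimate in R2}}\label{sec:plane}

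From now on the $\kappa_j$ are arbitrary non-decreasing surjections, so $\kappa_j(k+1)-\kappa_j(k)\in\{0,1\}$. A \emph{box of generation $k$} is a product of dyadic intervals of lengths $2^{-\kappa_1(k)},\dots,2^{-\kappa_n(k)}$. Let $\cF^j_k$ be the $\sigma$-algebra for which $\E^j_k$ is the conditional expectation. Then
\begin{equation}\label{eqn:regular}
|\Delta^j_kF|\text{ is $\cF^j_k$-measurable},\qquad \E^j_k|F|\le2\,\E^j_{k-1}|F|.
\end{equation}

Fix an integer $N\ge1$. No constant will depend on $N$ or on the $\kappa_j$. Let $\cV$ be the real linear span of the indicator functions of boxes of generation $N$, and let $\cV^j=\{F\in\cV:\E^j_0F=0\}$. For $F\in\cV^j$ we have $\E^j_kF=\sum_{0\le l<k}\Delta^j_lF$ and $\E^j_NF=F$. We call $F\in\cV^j$ a \emph{$j$-atom of size $\mu$} if
\[ S^jF\le1\text{ everywhere}\qquad\text{and}\qquad|\{S^jF\ne0\}|\le\mu. \]
By \eqref{eqn:burkholder}, such an atom satisfies $\|M^jF\|_p\lesssim_p\mu^{1/p}$ for $1<p<\infty$.

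For the rest of this section $n=2$, and
\[ \Pi(F,G)=\sum_{k=0}^{N-1}(\E^1_kF)(\Delta^2_kG). \]

\begin{prop}\label{prop:bilinear}
Let $F$ be a $1$-atom and $G$ a $2$-atom, both of size $\mu$. Then $\|\Pi(F,G)\|_s\lesssim_s\mu^{1/s}$ for every $s\in[1,\infty)$.
\end{prop}

This follows from a restricted type estimate with a logarithmic loss.

\begin{lemma}\label{lem:log}
Let $F,G$ be as in Proposition \ref{prop:bilinear} and assume also that $M^1F\le1$. Let $H\in\cV$ satisfy $|H|\le\one_E$, where $0<|E|\le\mu$. Then
\[ \Big|\int H\,\Pi(F,G)\Big|\lesssim|E|\,\Big(\log_2\frac{2\mu}{|E|}\Big)^2. \]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:bilinear}]
Let $\lambda\ge1$ and stop the martingale $\E^1_kF$ when it first exceeds $\lambda$ in absolute value:
\[ \widetilde F=\sum_{k=0}^{N-1}\one_{\{\max_{l\le k}|\E^1_lF|\le\lambda\}}\Delta^1_kF. \]
Then $\widetilde F/(2\lambda)$ satisfies the hypotheses of Lemma \ref{lem:log}, and $\Pi(F,G)=\Pi(\widetilde F,G)$ on the set $\{M^1F\le\lambda\}$. Both paraproducts vanish outside $\{S^2G\ne0\}$, a set of measure at most $\mu$. Let $E=\{|\Pi(\widetilde F,G)|>\lambda^2\}$ and $H=\one_E\operatorname{sgn}\Pi(\widetilde F,G)$. If $|E|>0$, the lemma gives $\lambda\lesssim(\log_2(2\mu/|E|))^2$. So $|E|\le2\mu e^{-c\sqrt\lambda}$ for an absolute constant $c>0$, and for every $p\in(1,\infty)$,
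\[ |\{|\Pi(F,G)|>\lambda^2\}|\le|E|+|\{M^1F>\lambda\}|\lesssim_p\mu\lambda^{-p}. \]
Take $p>2s$ and integrate.
\end{proof}

The remainder of the section is the proof of Lemma \ref{lem:log}. Put
\[ X_k=\E^1_kF,\qquad\epsilon=|E|/\mu\in(0,1],\qquad\ell=\log_2(2/\epsilon)\ge1. \]

\subsection{Reduction to two estimates}

For $0\le k\le N$ define the weights
\[ v_k=\max\Big(\epsilon,\,2\max_{-1\le l<k}\E^1_l|H|\Big),\qquad u_k=\max\Big(\epsilon,\,2\max_{-1\le l<k}\E^2_l|H|\Big). \]
They are non-decreasing in $k$ and take values in $[\epsilon,2]$. The weight $v_k$ is $\cF^1_{k-1}$-measurable and $u_k$ is $\cF^2_{k-1}$-measurable. By \eqref{eqn:regular},
\begin{equation}\label{eqn:dominate}
\E^1_k|H|\le v_k,\qquad\E^2_k|H|\le u_k.
\end{equation}
Doob's weak type inequality gives $|\{v_N>\lambda\}|\le2|E|/\lambda$ for $\lambda\ge\epsilon$, and likewise for $u_N$. Integrating over $\epsilon\le\lambda\le2$, we find
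\begin{equation}\label{eqn:weights}
\int(v_N-\epsilon)\le2\ell|E|,\qquad\int(u_N-\epsilon)\le2\ell|E|.
\end{equation}
Since $F$ and $G$ are atoms and $\epsilon\mu=|E|$, it follows that
\begin{equation}\label{eqn:weightedS}
\int v_N(S^1F)^2\le3\ell|E|,\qquad\int u_N(S^2G)^2\le3\ell|E|.
\end{equation}

Define operators on $\cV$ by
\[ P_kf=v_k^{-1}\E^1_k(Hf),\qquad Q_kg=u_k^{-1}\E^2_k(Hg). \]
By \eqref{eqn:dominate} they are contractions in the supremum norm. For integers $\nu\ge0$ consider the vectors
\[ \Phi_\nu=\Big(u_{k+1}^{-1/2}\,\Delta^2_k\big(H\,(P_kQ_k)^\nu X_k\big)\Big)_{0\le k<N} \]
in the Hilbert space $L^2(\R^2;\R^N)$, whose norm we denote by $\|\cdot\|$. By the Cauchy--Schwarz inequality and \eqref{eqn:weightedS},
\begin{equation}\label{eqn:phi0}
\Big|\int H\,\Pi(F,G)\Big|=\Big|\sum_{k=0}^{N-1}\int\Delta^2_k(HX_k)\,\Delta^2_kG\Big|\le\|\Phi_0\|\,(3\ell|E|)^{1/2}.
\end{equation}
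In the next two subsections we will prove that
\begin{align}
\Big\|\sum_{\nu\ge0}t^{2\nu+1}\Phi_\nu\Big\|^2&\le8\ell|E|&&\text{for all real $t$ with }|t|\le\tfrac12,\label{eqn:fine}\\
\|\Phi_\nu\|^2&\le5\epsilon^{-3}|E|&&\text{for all }\nu\ge1.\label{eqn:crude}
\end{align}
Let us first see how they imply the lemma. Set $d=\lceil\ell\rceil$ and $p(t)=\sum_{\nu=0}^dt^{2\nu+1}\Phi_\nu$. Since $4^{-d}\le\epsilon^2/4$, the two estimates give
\[ \|p(t)\|\le(8\ell|E|)^{1/2}+4^{-d}(5\epsilon^{-3}|E|)^{1/2}\lesssim(\ell|E|)^{1/2}\qquad(|t|\le\tfrac12). \]
Bernstein's inequality \cite[\S5.1]{BE95} says in particular that a real polynomial $q$ of degree at most $D$ satisfies $|q'(0)|\le D\max_{[-1,1]}|q|$. Applying it to the inner products of $p(t/2)$ with unit vectors, we obtain
\[ \|\Phi_0\|=\|p'(0)\|\le2(2d+1)\max_{|t|\le1/2}\|p(t)\|\lesssim\ell^{3/2}|E|^{1/2}. \]
In view of \eqref{eqn:phi0}, this is the assertion of Lemma \ref{lem:log}.

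\subsection{A minimization problem}

Here we prove \eqref{eqn:fine}. Fix a real $t$ with $|t|\le\frac12$, and for $0\le k\le N$ put
\[ g_k=\sum_{\nu\ge0}t^{2\nu}(P_kQ_k)^\nu X_k,\qquad f_k=tQ_kg_k. \]
The series converges uniformly and its terms are supported in a fixed compact set, so $f_k,g_k\in\cV$. As $|X_k|\le1$, we have
\begin{equation}\label{eqn:supbounds}
|g_k|\le\tfrac43,\qquad|g_k-X_k|\le\tfrac13,\qquad|f_k|\le\tfrac23.
\end{equation}
The function $f_k$ is $\cF^2_k$-measurable, $g_k$ is $\cF^1_k$-measurable, and
\begin{equation}\label{eqn:euler}
v_k(g_k-X_k)=t\,\E^1_k(Hf_k),\qquad u_kf_k=t\,\E^2_k(Hg_k).
\end{equation}

On pairs of functions $f,g\in\cV$ with $f$ being $\cF^2_k$-measurable and $g$ being $\cF^1_k$-measurable, consider the functional
\[ \cJ_k(f,g)=\int\Big(v_k(g-X_k)^2+u_kf^2-2tHfg\Big). \]
It is minimized by $(f_k,g_k)$. Indeed, for any such pair $(f,g)$, the equations \eqref{eqn:euler} give
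\[ \cJ_k(f_k+f,g_k+g)-\cJ_k(f_k,g_k)=\int\big(v_kg^2+u_kf^2-2tHfg\big), \]
and this is non-negative because, by \eqref{eqn:dominate},
\[ 2\int|Hfg|\le\int(\E^1_k|H|)\,g^2+\int(\E^2_k|H|)\,f^2\le\int\big(v_kg^2+u_kf^2\big). \]
We note that
\begin{equation}\label{eqn:ends}
\min\cJ_0\le\cJ_0(0,X_0)=0,\qquad\min\cJ_N\ge-\int|Hf_Ng_N|\ge-|E|.
\end{equation}

For $0\le k<N$ let
\[ \phi_k=t\,u_{k+1}^{-1}\,\Delta^2_k(Hg_k). \]
The left side of \eqref{eqn:fine} equals $\sum_k\int u_{k+1}\phi_k^2$. Since $u_{k+1}$ is $\cF^2_k$-measurable, we have $\phi_k=\Delta^2_k\phi_k$. Hence
\[ \int u_{k+1}f_k\phi_k=0,\qquad t\int Hg_k\phi_k=\int u_{k+1}\phi_k^2. \]
Since $v_{k+1}$ is $\cF^1_k$-measurable, we also have
\[ \int v_{k+1}(g_k-X_{k+1})^2=\int v_{k+1}(g_k-X_k)^2+\int v_{k+1}(\Delta^1_kF)^2. \]
The pair $(f_k+\phi_k,g_k)$ is admissible for $\cJ_{k+1}$, and the last three identities give
\begin{align*}
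\min\cJ_{k+1}\le\cJ_{k+1}(f_k+\phi_k,g_k)
&=\min\cJ_k-\int u_{k+1}\phi_k^2+\int v_{k+1}(\Delta^1_kF)^2\\
&\qquad+\int(v_{k+1}-v_k)(g_k-X_k)^2+\int(u_{k+1}-u_k)f_k^2.
\end{align*}
We sum in $k$ and use \eqref{eqn:supbounds}, \eqref{eqn:ends} and the monotonicity of the weights. The result is
\[ \sum_{k=0}^{N-1}\int u_{k+1}\phi_k^2\le|E|+\int v_N(S^1F)^2+\int(v_N-\epsilon)+\int(u_N-\epsilon). \]
By \eqref{eqn:weights} and \eqref{eqn:weightedS} this is at most $8\ell|E|$, which proves \eqref{eqn:fine}.

\subsection{The higher coefficients}

It remains to prove \eqref{eqn:crude}. We use the box norm telescoping of \cite{Kov12}, applied to a function that changes with the scale. For a rectangle $I\times J$ and $W\in\cV$ let
\[ B_{I,J}(W)=\fint_I\fint_I\Big(\fint_JW(x,y)W(x',y)\,dy\Big)^2dx\,dx'. \]
Expanding the square shows that this expression is symmetric in the roles of the two variables. For a box $I\times J$ of generation $k$, let $h_J$ be $1$ on the left half of $J$ and $-1$ on the right half if $\kappa_2(k+1)>\kappa_2(k)$, and let $h_J=0$ otherwise. With sums over the boxes of generation $k$, define
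\begin{align*}
\beta_k(W)&=\sum_{I\times J}|I||J|\,B_{I,J}(W),\\
\gamma_k(W)&=\sum_{I\times J}|I||J|\fint_I\fint_I\Big(\fint_JW(x,y)W(x',y)h_J(y)\,dy\Big)^2dx\,dx'.
\end{align*}
We pass from generation $k$ to generation $k+1$ by first subdividing the intervals $J$ and then the intervals $I$. By the identity $\frac12(a^2+b^2)=(\frac{a+b}2)^2+(\frac{a-b}2)^2$, the first operation increases the sum $\beta_k(W)$ by exactly $\gamma_k(W)$. By symmetry the second does not decrease it. Thus
\begin{equation}\label{eqn:telescope}
\gamma_k(W)\le\beta_{k+1}(W)-\beta_k(W).
\end{equation}
Since $B_{I,J}$ is an average of products of four values of $W$, we also have, for $|W|,|W'|\le K$,
\begin{equation}\label{eqn:lipschitz}
0\le\beta_k(W)\le K^3\|W\|_1,\qquad|\beta_k(W)-\beta_k(W')|\le4K^3\|W-W'\|_1.
\end{equation}

Let $W_k=Hv_k^{-1/2}$. Then $|W_k|\le\epsilon^{-1/2}\one_E$. Because $v_k$ is monotone in $k$, we have $\sum_k\|W_k-W_{k+1}\|_1\le\epsilon^{-1/2}|E|$. So \eqref{eqn:telescope} and \eqref{eqn:lipschitz} give
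\begin{equation}\label{eqn:gammasum}
\sum_{k=0}^{N-1}\gamma_k(W_k)\le\beta_N(W_N)+\sum_{k=0}^{N-1}|\beta_{k+1}(W_k)-\beta_{k+1}(W_{k+1})|\le5\epsilon^{-2}|E|.
\end{equation}

Now let $\nu\ge1$ and fix $k$. We can write $(P_kQ_k)^\nu X_k=P_kf$, where $f$ is $\cF^2_k$-measurable and $|f|\le1$. On a box $I\times J$ of generation $k$, the function $f$ depends only on the first variable and $v_k$ only on the second. Hence, for $(x,y)\in I\times J$,
\[ |\Delta^2_k(HP_kf)(x,y)|=\Big|\fint_If(x')\fint_JW_k(x,y')W_k(x',y')h_J(y')\,dy'\,dx'\Big|. \]
The Cauchy--Schwarz inequality in $x'$ yields $\|\Delta^2_k(HP_kf)\|_2^2\le\gamma_k(W_k)$. Combining this with $u_{k+1}\ge\epsilon$ and \eqref{eqn:gammasum}, we obtain \eqref{eqn:crude}. The proof of Lemma \ref{lem:log} is complete.

\section{\texorpdfstring{An estimate in $\R^n$}{An estimate in Rn}}\label{sec:space}

We now prove Theorem \ref{thm:dyadic}. By monotone convergence we may restrict $a,b$ to a finite range, and the resulting operator is continuous from $L^{p_1}\times\dots\times L^{p_n}$ to $L^r$. The dyadic step functions $F$ such that $\E^j_kF=0$ for some $k$ are dense in $L^{p_j}$. So, after splitting into real and imaginary parts and shifting the index $k$, we may assume that $F_j\in\cV^j$ for some $N$. Only the indices $0\le a<b\le N$ then matter.

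\subsection{A time change}

For $F\in\cV^j$ let $\sigma_k=\sum_{0\le l<k}|\Delta^j_lF|^2$. For an interval $I\subset[0,\infty)$ define
\[ F^I=\sum_{k=0}^{N-1}w^I_k\,\Delta^j_kF,\qquad w^I_k=\frac{|I\cap[\sigma_k,\sigma_{k+1})|}{\sigma_{k+1}-\sigma_k}, \]
with $w^I_k=0$ where the denominator vanishes. By \eqref{eqn:regular}, $w^I_k$ is $\cF^j_k$-measurable. Therefore $F^I\in\cV^j$ and $\Delta^j_kF^I=w^I_k\Delta^j_kF$. Since $0\le w^I_k\le1$,
\begin{equation}\label{eqn:timechange}
(S^jF^I)^2\le|I\cap[0,(S^jF)^2)|.
\end{equation}
At each fixed point $x$, the map $I\mapsto\Delta^j_kF^I(x)$ is countably additive and ignores null sets. Moreover,
\begin{equation}\label{eqn:recover}
\Delta^j_kF^I(x)=\one_{a\le k<b}\,\Delta^j_kF(x)\qquad\text{if }I=[\sigma_a(x),\sigma_b(x)).
\end{equation}

\subsection{The estimate for atoms}

\begin{prop}\label{prop:atoms}
Let $F_j$ be a $j$-atom of size $\mu$ for $j=1,\dots,n$. Then for $20<s<\infty$,
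\[ \|\Pi_*(F_1,\dots,F_n)\|_s\lesssim_{n,s}\mu^{1/s}. \]
\end{prop}

\begin{proof}
For $j<n$ write $\Pi^j(F,G)=\sum_k(\E^j_kF)(\Delta^n_kG)$. Let $F$ be a $j$-atom and $G$ an $n$-atom of size $\mu$. Their restrictions to a plane parallel to $e_j$ and $e_n$ are atoms. We may take as their common size the sum of the areas of $\{S^jF\ne0\}$ and $\{S^nG\ne0\}$ in that plane, and this sum has integral at most $2\mu$ over the remaining variables. So Proposition \ref{prop:bilinear} gives $\|\Pi^j(F,G)\|_s\lesssim_s\mu^{1/s}$ for all $s\in[1,\infty)$.

We first convert this into pointwise H\"older estimates, as in Kolmogorov's continuity criterion. With suprema over dyadic intervals $I,J\subset[0,1)$, let
\[ \Gamma=\sum_{j\le n}\sup_I\frac{|F_j^I|}{|I|^{2/5}}+\sum_{j<n}\sup_{I,J}\Big(\frac{|\Pi^j(F_j^I,F_n^J)|}{|I|^{2/5}|J|^{2/5}}\Big)^{1/2}. \]
By \eqref{eqn:timechange}, $|I|^{-1/2}F_j^I$ is a $j$-atom of size $\mu$. Bounding the suprema by $\ell^s$ sums, we get for every $s>20$
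\begin{equation}\label{eqn:Gamma}
\|\Gamma\|_s^s\lesssim\mu\sum_I|I|^{s/10}+\mu\Big(\sum_I|I|^{s/20}\Big)^2\lesssim\mu.
\end{equation}
Up to a null set, any interval $I\subset[0,1)$ is a disjoint union of dyadic intervals $I'$ with at most two of each length, and then $\sum|I'|^{2/5}\lesssim|I|^{2/5}$. By additivity, at every point and for \emph{all} intervals $I,J\subset[0,1)$,
\begin{equation}\label{eqn:allintervals}
|F_j^I|\lesssim\Gamma|I|^{2/5},\qquad|\Pi^j(F_j^I,F_n^J)|\lesssim\Gamma^2|I|^{2/5}|J|^{2/5}.
\end{equation}

Fix a point $x$ with $\Gamma(x)<\infty$ and suppress it from the notation. Write $X^j_k=\E^j_kF_j$ and $Y_k=X^n_k$, and for $0\le a<b\le N$ put
\[ \omega(a,b)=\sum_{j=1}^n\sum_{a\le k<b}|\Delta^j_kF_j|^2,\qquad L^j_{a,b}=\sum_{a\le k<b}(X^j_k-X^j_a)(Y_{k+1}-Y_k). \]
The function $\omega$ is additive over adjacent intervals and is at most $n$. By \eqref{eqn:recover} and \eqref{eqn:allintervals},
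\begin{equation}\label{eqn:holder}
|X^j_b-X^j_a|\lesssim\Gamma\,\omega(a,b)^{2/5},\qquad|L^j_{a,b}|\lesssim\Gamma^2\omega(a,b)^{4/5}.
\end{equation}
As $X^j_0=0$, we also have $|X^j_k|\lesssim\Gamma$.

Next comes the sewing argument. Let $Z_k=\prod_{i<n}X^i_k$ and $Z^j_k=\prod_{i<n,\,i\ne j}X^i_k$, and define
\[ \Xi_{a,b}=Z_a(Y_b-Y_a)+\sum_{j<n}Z^j_aL^j_{a,b}. \]
Then $|\Xi_{a,b}|\lesssim\Gamma^n$ and $\Xi_{k,k+1}=Z_k(Y_{k+1}-Y_k)$. For $a<c<b$ we have
\[ L^j_{a,b}=L^j_{a,c}+L^j_{c,b}+(X^j_c-X^j_a)(Y_b-Y_c), \]
and therefore
\[ \Xi_{a,c}+\Xi_{c,b}-\Xi_{a,b}=\Big(Z_c-Z_a-\sum_{j<n}Z^j_a(X^j_c-X^j_a)\Big)(Y_b-Y_c)+\sum_{j<n}(Z^j_c-Z^j_a)L^j_{c,b}. \]
The expression in the large parentheses is the remainder in the first order Taylor expansion of a product. So \eqref{eqn:holder} gives
\begin{equation}\label{eqn:defect}
|\Xi_{a,c}+\Xi_{c,b}-\Xi_{a,b}|\lesssim\Gamma^n\omega(a,b)^{6/5}.
\end{equation}
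In any partition $a=k_0<\dots<k_m=b$ with $m\ge2$ there is an interior point $k_i$ with $\omega(k_{i-1},k_{i+1})\le2n/(m-1)$. By \eqref{eqn:defect}, deleting this point changes $\sum_l\Xi_{k_l,k_{l+1}}$ by $O(\Gamma^n(m-1)^{-6/5})$. Start from the partition into unit steps and delete points until only $a$ and $b$ remain. This shows that
\[ \Big|\sum_{a\le k<b}Z_k(Y_{k+1}-Y_k)\Big|\lesssim|\Xi_{a,b}|+\Gamma^n\sum_{m\ge1}m^{-6/5}\lesssim\Gamma^n. \]
Hence $\Pi_*(F_1,\dots,F_n)\lesssim\Gamma^n$, and the claim follows from \eqref{eqn:Gamma} with $ns$ in place of $s$.
\end{proof}

\subsection{Summing the atoms}

Let $F_j\in\cV^j$. By \eqref{eqn:burkholder} we may normalize so that $\|S^jF_j\|_{p_j}=1$. We use a version of the atomic decomposition of martingales \cite{Her74}. For $m\in\Z$ put
\[ F_{j,m}=2^{-m}F_j^{[4^{m-1},4^m)},\qquad\Omega_{j,m}=\{S^jF_j>2^{m-1}\}. \]
Then
\begin{equation}\label{eqn:levels}
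\sum_{m\in\Z}2^{mp_j}|\Omega_{j,m}|\lesssim1.
\end{equation}
By \eqref{eqn:timechange}, $F_{j,m}$ is a $j$-atom of size $|\Omega_{j,m}|$, and all its martingale differences vanish outside $\Omega_{j,m}$. Also $\Delta^j_kF_j=\sum_m2^m\Delta^j_kF_{j,m}$, with absolute convergence at every point. For $\bm\in\Z^n$ let $R_\bm=\Pi_*(F_{1,m_1},\dots,F_{n,m_n})$. Then
\begin{equation}\label{eqn:atomsum}
\Pi_*(F_1,\dots,F_n)\le\sum_{\bm\in\Z^n}2^{m_1+\dots+m_n}R_\bm,
\end{equation}
and $R_\bm$ vanishes outside $\bigcap_j\Omega_{j,m_j}$.

Fix $s>\max(20,2p_1,\dots,2p_n)$. Proposition \ref{prop:atoms} gives $\|R_\bm\|_s^s\lesssim\sum_j|\Omega_{j,m_j}|$. Let
\[ \alpha(\bm)=\min_jm_jp_j,\qquad\beta(\bm)=\max_jm_jp_j,\qquad R=\Big(\sum_\bm2^{2\alpha(\bm)-\beta(\bm)}R_\bm^s\Big)^{1/s}. \]
If one coordinate $m_j$ is held fixed, the sum of $2^{\alpha(\bm)-\beta(\bm)}$ over the other coordinates is $O(1)$. By \eqref{eqn:levels},
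\[ \|R\|_s^s\lesssim\sum_{j=1}^n\sum_\bm2^{\alpha(\bm)-\beta(\bm)}\,2^{m_jp_j}|\Omega_{j,m_j}|\lesssim1. \]

Let $\Sigma=\sum_j(2S^jF_j)^{p_j}$, so that $\|\Sigma\|_1\lesssim1$. At a point where $R_\bm\ne0$ we have $2^{m_jp_j}=2^{-l_j}\Sigma$ with real numbers $l_j\ge0$. At such a point,
\[ 2^{m_1+\dots+m_n}=\Sigma^{1/r}\prod_j2^{-l_j/p_j},\qquad R_\bm\le2^{(\beta(\bm)-2\alpha(\bm))/s}R\le R\,\Sigma^{-1/s}\prod_j2^{2l_j/s}. \]
As $m_j$ varies, $l_j$ runs through the non-negative part of an arithmetic progression with step $p_j$. Since $2/s<1/p_j$, summing the geometric series in \eqref{eqn:atomsum} gives
\[ \Pi_*(F_1,\dots,F_n)\lesssim R\,\Sigma^{1/r-1/s}. \]
By H\"older's inequality, the $L^r$ norm of the right side is at most $\|R\|_s\|\Sigma\|_1^{1/r-1/s}\lesssim1$. This proves Theorem \ref{thm:dyadic}.

\section{Some comments on the exponents}\label{sec:comments}

We still owe the last assertion of Theorem \ref{thm:main}. Let $p_0,\dots,p_n\in[1,\infty]$ satisfy $\sum_{j=0}^np_j^{-1}=1$. If $p_1,\dots,p_n$ are finite, then each of them exceeds one because $n\ge2$, and \eqref{eqn:exponents} holds with $r=p_0'$. So \eqref{eqn:formbound} follows from \eqref{eqn:maxbound} and H\"older's inequality. If $p_j=\infty$ for some $j\in\{1,\dots,n\}$, then \eqref{eqn:formbound} is false by the example in \cite[\S4]{DR21}, in which $F_j$ is the indicator function of the half-space $\{x_j>0\}$.

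Theorem \ref{thm:smooth} also bears on two recent results. Lin and Slav\'ikov\'a \cite{LS26} bound the bilinear twisted paraproduct with a homogeneous kernel whose angular part has mean zero and lies in $L^q(\mathbb{S}^1)$, $q>1$, in the range $1\le r<2$. They point out that their theorem extends to any larger range in which the smooth twisted paraproduct is bounded, and Theorem \ref{thm:smooth} supplies the range $2\le r<\infty$. In \cite{DFR26}, the lack of bounds for the anisotropic twisted paraproduct is identified as the main obstruction to bounding the curved simplex Hilbert transform in dimensions $n\ge4$. Theorem \ref{thm:smooth} provides those bounds; we have not carried out the remaining parts of that argument.

Finally, we have not considered weak type estimates at $p_j=1$, and we make no claim about the growth of the constants as $n\to\infty$.

\end{document}
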